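\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bF}{\mathbf F}
\newcommand{\bU}{\mathbf U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Op}{Op}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp well-posedness of current-vortex sheets]{Sharp well-posedness of current-vortex sheets for the incompressible MHD equations}
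\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, under the Syrovatskij condition, the current-vortex sheet problem of three-dimensional ideal incompressible magnetohydrodynamics is well-posed in the sense of Hadamard in $H^s$ for every real $s>5/2$, and in $B^{5/2}_{2,1}$. The sheet need not be a graph, and the solutions obey a continuation criterion of Beale--Kato--Majda type. Both hypotheses are sharp. Generic data that violate the Syrovatskij condition have no $H^s$ solution, and norm inflation occurs among uniformly stable sheets for every $0<s\le 5/2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}

Let $\Omega=\T^2\times(-1,1)$, where $\T=\R/2\pi\Z$, and call $\Gamma^\pm=\T^2\times\{\pm1\}$ the walls. Two ideal conducting fluids with constant densities $\rho^\pm>0$ fill the regions $\Omega_t^\pm$ above and below a moving surface $\Gamma_t$, the current-vortex sheet. The velocity $u$, the magnetic field $h$ (in units of velocity) and the total pressure $p$ satisfy
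\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\pa_tu+u\cdot\na u-h\cdot\na h+\rho^{-1}\na p=0&&\text{in }\Omega_t^\pm,\\
&\pa_th+u\cdot\na h-h\cdot\na u=0,\qquad \dv u=\dv h=0&&\text{in }\Omega_t^\pm,\\
&[p]=0,\qquad u^\pm\cdot n=\mathcal V,\qquad h^\pm\cdot n=0&&\text{on }\Gamma_t,\\
&u_3=h_3=0&&\text{on }\Gamma^\pm.
\end{aligned}\right.
\end{equation}
Here $n$ is the unit normal of $\Gamma_t$, $\mathcal V$ is its normal speed, and $[p]=p^+-p^-$. We drop the superscripts $\pm$ from statements that hold in each phase.

A \emph{chart} is a smooth diffeomorphism $\Theta$ of $\ov\Omega$ that preserves volume, orientation and each wall. We consider sheets of the form
\[
\Gamma=\Theta\big(\{y_3=f(y')\}\big),\qquad y'\in\T^2,\quad |f|<1 .
\]
The identity chart gives graphs. Every $C^1$ torus separating the walls has this form: it is isotopic to a flat torus by \cite{Wa}, and Moser's theorem takes care of the volume.

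For $s>5/2$, let $\cM^s$ be the set of \emph{states} $U=(\Gamma,u^\pm,h^\pm)$ such that $f\in H^{s+1/2}(\T^2)$ in some chart, and $u^\pm,h^\pm\in H^s(\Omega^\pm)$ are divergence free, are tangent to the walls, and satisfy $[u]\cdot n=h^\pm\cdot n=0$ on $\Gamma$. In a given chart we put
\[
\|U\|_s=\|f\|_{H^{s+1/2}}+\sum_\pm\|(u^\pm,h^\pm)\|_{H^s(\Omega^\pm)} .
\]
A sequence of states converges if, in a common chart, the functions $f$ converge in $H^{s+1/2}$ and the fields have extensions that converge in $H^s(\T^2\times\R)$. A \emph{solution of class $\cM^s$} is a family of states $U(t)$, with $f,u^\pm,h^\pm$ continuous in time and space, that solves \eqref{mhd} with a pressure $p\in L^1_tH^1(\Omega)$. We require that, locally in time, it lies in one chart with $\|U(t)\|_s$ and $(1-\|f(t)\|_\infty)^{-1}$ bounded.

Put $\kappa^\pm=\rho^\pm/(\rho^++\rho^-)$ and
\begin{equation}\label{Lambda}
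\Lambda(U)=\min_{x\in\Gamma}\ \min_{\tau\in T_x\Gamma,\,|\tau|=1}\Big\{\kappa^+(h^+\cdot\tau)^2+\kappa^-(h^-\cdot\tau)^2-\kappa^+\kappa^-([u]\cdot\tau)^2\Big\}.
\end{equation}
The inequality $\Lambda(U)>0$ is equivalent to the Syrovatskij condition
\begin{equation}\label{syr}
\kappa^+|h^+\times[u]|^2+\kappa^-|h^-\times[u]|^2<|h^+\times h^-|^2\quad\text{on }\Gamma .
\end{equation}
Indeed, both fail where $h^+$ and $h^-$ are collinear. Elsewhere $[u]=ah^++bh^-$, and both say that $\kappa^-a^2+\kappa^+b^2<1$.

\subsection{Backgrounds}

Without a magnetic field, a vortex sheet is subject to the Kelvin--Helmholtz instability, and its evolution is ill-posed \cite{Eb}. Syrovatskij \cite{Sy} and Axford \cite{Ax} found that a planar sheet satisfying \eqref{syr} is linearly stable. Estimates for linearized problems were obtained in \cite{Tr,MTT}, and nonlinear a priori estimates under a stronger condition in \cite{CMST}.

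Sun, Wang and Zhang \cite{SWZ} first solved the nonlinear problem under \eqref{syr}. For graphs and equal densities, they proved existence and uniqueness in $L^\infty_t\cM^s$ for integers $s\ge3$. Liu and Xin \cite{LX} treated general tori and arbitrary densities, and proved continuous dependence, for $s=3k/2$ with an integer $k\ge3$. As far as we know, these are the best results on \eqref{mhd}. Surface tension is studied in \cite{LL,LX}, and global solutions in two dimensions in \cite{CL}. Ill-posedness in the sense of \cite{Eb} is known for certain unstable sheets; see Xie, Guo and Zhao \cite{XGZ} and the references there.

For the one-phase free boundary MHD problem under the Taylor sign condition, Ifrim, Pineau, Tataru and Taylor \cite{IPTT} proved well-posedness for $s>5/2$ together with a continuation criterion; see also \cite{HY}. That mechanism of stabilization is different from \eqref{syr}. For the Euler equations in $\R^3$ the exponent $5/2$ is sharp, by work of Bourgain and Li \cite{BL} and Luo \cite{Luo}.

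\subsection{Main results}

\begin{theorem}\label{thm:wp}
Let $s>5/2$, and let $U_0\in\cM^s$ satisfy $\Lambda(U_0)>0$.
\begin{itemize}
\item[1.] There are $T>0$ and a solution $U\in C([0,T];\cM^s)$ of \eqref{mhd} with $U(0)=U_0$ and $\Lambda(U(t))>0$. In a given chart, $T$ depends only on $s$, $\rho^\pm$ and upper bounds for $\|U_0\|_s$, $\Lambda(U_0)^{-1}$ and $(1-\|f_0\|_\infty)^{-1}$.
\item[2.] It is the only solution of class $\cM^s$ with these data.
\item[3.] If $U_0^n\to U_0$ in $\cM^s$, then for large $n$ the solutions $U^n$ exist on $[0,T]$, and they converge to $U$ in $C([0,T];\cM^s)$.
\item[4.] If $U_0\in\cM^\sigma$ with $\sigma>s$, then $U\in C([0,T];\cM^\sigma)$.
\end{itemize}
The same holds for $s=5/2$ if $H^s$ and $H^{s+1/2}$ are replaced by $B^{5/2}_{2,1}$ and $B^3_{2,1}$.
\end{theorem}

Fix any $\alpha\in(0,1)$. In a given chart, put
\begin{align*}
\cA(U)&=\|f\|_{C^{1,\alpha}}+(1-\|f\|_\infty)^{-1}+\sum_\pm\|(u^\pm,h^\pm)\|_{C^\alpha(\Omega^\pm)},\\
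\mathfrak b(t)&=\|\na^2f\|_\infty+\|\na\pa_tf\|_\infty+\sum_\pm\|(\curl u^\pm,\curl h^\pm)\|_{L^\infty(\Omega_t^\pm)} .
\end{align*}

\begin{theorem}\label{thm:bkm}
Let $s>5/2$ and $T<\infty$, and let $U\in C([0,T);\cM^s)$ be a solution that lies in one chart. If
\[
\sup_{t<T}\cA(U(t))<\infty,\qquad \inf_{t<T}\Lambda(U(t))>0,\qquad\int_0^T\mathfrak b(t)\,dt<\infty,
\]
then $U$ extends beyond $T$ as a continuous $\cM^s$-valued solution.
\end{theorem}

The next two theorems show that both hypotheses of Theorem \ref{thm:wp} are needed. Call $U_0\in\cM^s$ \emph{solvable} if it is the initial value of a solution of class $\cM^s$ on some interval $[0,T]$ with $T>0$.

\begin{theorem}\label{thm:non}
Let $s>5/2$. The solvable data with $\Lambda\le0$ form a meagre subset of $\cM^s$, and the data that are not solvable are dense in $\{\Lambda\le0\}$. Hence the interior of the set of solvable data is exactly $\{\Lambda>0\}$.
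\end{theorem}

\begin{theorem}\label{thm:inf}
There is a smooth steady solution $U_*$, with zero velocity and $\Lambda(U_*)>0$, that has the following property. For every $0<s\le5/2$ and $\eps>0$ there is a smooth solution on an interval $[0,T]$ with $T\le\eps$, whose data differ from $U_*$ only in $u^+$, such that $\Lambda(U(t))\ge\Lambda(U_*)/2$ on $[0,T]$ and
\[
\|u^+(0)\|_{H^s}\le\eps,\qquad\|u^+(T)\|_{H^s}\ge\eps^{-1}.
\]
\end{theorem}

The magnetic field of $U_*$ vanishes in a layer away from the sheet, as Theorem \ref{thm:wp} allows. In the whole space, a nonzero background field permits exponents below $5/2$ \cite{Zh,Gi}. We do not decide whether this also happens for sheets under the extra assumption that $|h|$ is bounded below.

We describe the proofs. The framework is that of \cite{SWZ}: the height $f$ solves a wave equation, the vorticity and current are transported, and a div-curl system recovers the fields. The source of the wave equation contains the sum of the normal derivatives of the pressure on the two sides, which is one derivative smoother than either term. In \cite{SWZ} this gain comes from paralinearizing two Dirichlet--Neumann operators. We obtain it by a duality argument in which the two boundary terms cancel exactly. We also express the pressure through operators of order zero.

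These two steps give an energy estimate that is linear in the $B^1_{\infty,1}$ norm of the solution. The use of a low norm $\cA$ together with a time-integrable control norm follows \cite{IPTT}. Rough solutions are then obtained as limits of the smooth solutions of \cite{LX}, by the method of Bona and Smith \cite{BS} in the frequency envelope form of \cite{IT}. Theorem \ref{thm:non} is a Lax--Mizohata argument (compare \cite{Me}) combined with Baire's theorem. For Theorem \ref{thm:inf} we place the Euler flows of \cite{BL,Luo} at a small scale inside one phase, and use the energy estimate to control the sheet.

Section 2 introduces the coordinates, and Sections 3 and 4 contain the two main elliptic estimates. In Section 5 we reformulate the problem. Sections 6 and 7 estimate solutions and their differences. Theorems \ref{thm:wp} and \ref{thm:bkm} are proved in Section 8, Theorem \ref{thm:non} in Section 9, and Theorem \ref{thm:inf} in Section 10. Section 11 is an appendix on products, commutators and elliptic equations in a strip.

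\section{Reference domain and flattening coordinates}

We write $X^\sigma=B^\sigma_{2,r}$. The regularity index of a solution is always \emph{admissible}: either $r=2$ and $\sigma>5/2$, so that $X^\sigma=H^\sigma$, or $r=1$ and $\sigma=5/2$. In three dimensions we then have
\[
X^\sigma\subset\cB:=B^1_{\infty,1}\subset W^{1,\infty},\qquad X^\sigma\subset W^{2,3}.
\]
We put $C^1_*=B^1_{\infty,\infty}$. The reference domains are $S^+=\T^2\times(0,1)$ and $S^-=\T^2\times(-1,0)$. A norm on $S=S^+\cup S^-$ is the sum of the norms on the two strips. The Littlewood--Paley operators $\Delta_k$, $k\ge0$, act in $y'$ only. Repeated indices are summed.

Fix a chart $\Theta$ and a number $A\ge1$, and consider states with $\cA(U)\le A$. \emph{Constants implicit in $\lesssim$ depend only on $A$, $\Theta$, $\rho^\pm$ and the indices of the spaces.} As in \cite{ABZ}, we flatten the sheet with a smoothing extension:
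\[
\cE f=(1-|y_3|)\,e^{\delta^2y_3^2\Delta_{y'}}f,\qquad \phi=y_3+\cE f,\qquad \Phi(y)=\Theta(y',\phi(y)).
\]
By Plancherel's theorem and interpolation, $\cE$ maps $X^{\sigma-1/2}(\T^2)$ to $X^\sigma(S)$ for $\sigma\geq1$. Since the heat operator averages the translates $f(y'+\delta y_3\eta)$ against a Gaussian in $\eta$, the map $\cE$ also preserves $W^{k,\infty}$ and $B^\sigma_{\infty,r}$ for $\sigma>0$. For a suitable $\delta=\delta(A)$,
\[
J:=\det\na\Phi=\pa_3\phi\ge1-\|f\|_\infty-C\delta\|\na f\|_\infty\ge(2A)^{-1}.
\]
Thus $\Phi$ is a bi-Lipschitz map of $\Omega$ that takes $S^\pm$ onto $\Omega^\pm$.

We use the Els\"asser fields $z=u+h$ and $w=u-h$. Every statement about $z$ also holds with $z$ and $w$ exchanged. Put $Z=z\circ\Phi$, $W=w\circ\Phi$, $P=p\circ\Phi$, and
\[
\ba=J(\na\Phi)^{-1}(\na\Phi)^{-T},\qquad Y=(\na\Phi)^TZ,\qquad \mathbf z=\ba Y=J(\na\Phi)^{-1}Z,\qquad\varpi=\curl Y.
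\]
The Piola transforms $\mathbf w,\mathbf u,\mathbf h$ are defined like $\mathbf z$, and $\varpi$ is the Piola transform of $\curl z$. The constraints on a state become linear:
\begin{equation}\label{constraints}
\begin{gathered}
\dv\mathbf u=\dv\mathbf h=0\ \text{ in }S^\pm,\qquad \mathbf h_3=0\ \text{ on }\pa S^\pm,\\
\mathbf u_3=0\ \text{ on }\Gamma^\pm,\qquad \mathbf u_3^+=\mathbf u_3^-=:\theta\ \text{ on }\{y_3=0\}.
\end{gathered}
\end{equation}
For a solution, $\pa_tf=\theta$ and $\pa_t\phi=\cE\theta$, because $\Theta$ preserves volume.

For a state of regularity $s$ we have $\Phi\in X^{s+1}(S)$. Therefore composition with $\Phi$ and with $\Phi^{-1}$ preserves $X^s$, its bounded sets and its convergent sequences, also when $f$ varies; see \cite{IKT}, and interpolate for $r=1$. We may thus work with
\[
N_\sigma=1+\|f\|_{X^{\sigma+1/2}}+\|(Z,W)\|_{X^\sigma(S)},\qquad B=1+\|(Z,W,\na\phi)\|_{\cB(S)}.
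\]
In Section 10 we also need two bounds that follow from the chain rule and the Gagliardo--Nirenberg inequality:
\begin{equation}\label{comp3}
\|v\circ\Phi\|_{H^3}\lesssim\|v\|_{H^3}+\|v\|_\infty\|\phi\|_{H^4},\qquad
\|v\|_{H^3}\lesssim\|v\circ\Phi\|_{H^3}+\|v\|_\infty\|\phi\|_{H^4}.
\end{equation}

For two states $U_1,U_2$ in the same chart, an overline denotes a difference, as in $\ov f=f_1-f_2$. We put
\[
d=\|\ov f\|_{H^{3/2}}+\|(\ov Z,\ov W)\|_{H^1(S)} .
\]
Whenever we estimate differences, both states satisfy $N_s\le M$ for an admissible $s$, and $C_M$ denotes a constant that may also depend on $M$.

A \emph{basic quantity} is a smooth function of $(y,\phi,\na\phi,\cE\theta,Z,W)$ on the set $\{J>0\}$. Examples are $\ba$, $Y$ and $\mathbf z$.

\begin{lemma}\label{lem:basic}
Every basic quantity $\mathfrak q$ satisfies
\[
\|\mathfrak q\|_{C^\alpha}\lesssim1,\qquad\|\mathfrak q\|_{\cB}\lesssim B,\qquad\|\mathfrak q\|_{X^\sigma}\lesssim N_\sigma,\qquad\|\ov{\mathfrak q}\|_{H^1}\le C_Md .
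\]
\end{lemma}

\begin{proof}
If $\mathfrak q$ does not involve $\cE\theta$, the first three bounds follow from \eqref{moser} and the mapping properties of $\cE$. For the last one, write $\ov{\mathfrak q}$ as a combination of the differences of its arguments with Lipschitz coefficients. This covers $\mathbf z$, hence the trace $\theta$ of $\mathbf z_3$, and hence $\cE\theta$. The general case now follows in the same way.
\end{proof}

\section{The sum of the conormal derivatives}

The next proposition is a quantitative form of the fact, proved in \cite[Section 3]{SWZ}, that the Dirichlet--Neumann operators of the two phases differ by an operator of order zero. What matters here is that $K$ enters linearly.

\begin{proposition}\label{prop:cancel}
Let $P\in H^2(S)$ have the same trace from both sides of $\{y_3=0\}$, and let $G\in H^1(S)$. Put $\bF=\ba\na P+G$, $F=\dv\bF$ in $S^\pm$, and $K=2+\|\na\ba\|_{L^\infty(S)}$. Then for $k\ge0$ and $\lambda=2^k$,
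\begin{equation}\label{cancel}
\lambda^{1/2}\big\|\Delta_k(\bF_3^++\bF_3^-)|_{y_3=0}\big\|_{L^2(\T^2)}\lesssim\|\Delta_kF\|_2+K\|\Delta_k\na P\|_2+\lambda\|G_k\|_2,
\end{equation}
where $G_k=\Delta_kG+[\Delta_k,\ba]\na P$.
\end{proposition}

\begin{proof}
Put $P_k=\Delta_kP$, so that $\Delta_k\bF=\ba\na P_k+G_k$. Let $\psi$ be a function on $\T^2$ with $\|\psi\|_2=1$ and spectrum in the support of the symbol of $\Delta_k$. If $\varphi\in H^1(S^\pm)$ equals $\psi$ on $\{y_3=0\}$ and vanishes on the wall, then
\begin{equation}\label{green}
\mp\int_{\T^2}\Delta_k\bF^\pm_3\,\psi=\int_{S^\pm}(\ba\na P_k+G_k)\cdot\na\varphi+\Delta_kF\,\varphi .
\end{equation}
If $\lambda\le K$, take $\varphi=(1-|y_3|)e^{-\lambda|y_3|}\psi$. Then $\|\varphi\|_2\lesssim\lambda^{-1/2}$ and $\|\na\varphi\|_2\lesssim\lambda^{1/2}$, and \eqref{cancel} follows.

Now let $\lambda>K$, and let $\ba^0(y')$ be the trace of $\ba$ from the side $S^\pm$. For $\xi\in\R^2\setminus\{0\}$, and with $i,j\in\{1,2\}$, put
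\[
\ell=\big(\ba^0_{33}\,\ba^0_{ij}\xi_i\xi_j-(\ba^0_{3j}\xi_j)^2\big)^{1/2},\qquad
\mu=\frac{-\mathrm i\,\ba^0_{3j}\xi_j\mp\ell}{\ba^0_{33}},\qquad\zeta=(\mathrm i\xi,\mu).
\]
Then, for the bilinear dot product,
\begin{equation}\label{root}
\ba^0\zeta\cdot\zeta=0,\qquad(\ba^0\zeta)_3=\mp\ell,\qquad \operatorname{Re}(y_3\mu)\le-c|y_3||\xi|\ \text{ in }S^\pm .
\end{equation}
The cofactor matrix of $\ba$ is $(\na\Phi)^T\na\Phi$, so $\ell=|\xi_1\pa_2\Phi-\xi_2\pa_1\Phi|$. This involves only tangential derivatives of $\Phi$. Hence \emph{$\ell$ is the same on both sides}.

For a symbol $b$, put $\Op(b)\psi=\sum_\xi e^{\mathrm iy'\cdot\xi}b(y,\xi)\widehat\psi(\xi)$. We say that $b$ has size $R$ if
\[
|\pa_\xi^\beta b|\lesssim R\lambda^{-|\beta|}e^{-c\lambda|y_3|}\qquad\text{for }|\beta|\le3,\ |\xi|\sim\lambda,
\]
with some $c\gtrsim1$. For fixed $y_3$, the kernel of $\Op(b)$ localized to $|\xi|\sim\lambda$ is then $\lesssim Re^{-c\lambda|y_3|}\lambda^2(1+\lambda|y'-x'|)^{-3}$. By Schur's test, $\|\Op(b)\psi\|_{L^2(S^\pm)}\lesssim R\lambda^{-1/2}$.

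Take $b_0=(1-|y_3|)e^{y_3\mu}$, $\varphi=\Op(b_0)\psi$ and $\mathbf V=\Op(\ba^0\zeta\,b_0)\psi$. The symbols $b_0$ and $\zeta b_0$ have sizes $1$ and $\lambda$. The symbol of $\na\varphi$ is $\zeta b_0$ plus a symbol of size $K$. Since $|\ba-\ba^0|\lesssim K|y_3|$, the symbol $(\ba-\ba^0)\zeta b_0$ has size $K$. By the first identity in \eqref{root}, the symbol of $\dv\mathbf V$ has size $K\lambda$. Therefore
\[
\|\varphi\|_2\lesssim\lambda^{-1/2},\quad\|\na\varphi\|_2\lesssim\lambda^{1/2},\quad\|\ba\na\varphi-\mathbf V\|_2\lesssim K\lambda^{-1/2},\quad\|\dv\mathbf V\|_2\lesssim K\lambda^{1/2}.
\]
We integrate $\na P_k\cdot\mathbf V$ by parts, and use the second identity in \eqref{root} and $\lambda\|P_k\|_2\lesssim\|\na P_k\|_2$. This gives
\[
\int_{S^\pm}\ba\na P_k\cdot\na\varphi=\int_{\T^2}P_k\Op(\ell)\psi+O\big(K\lambda^{-1/2}\|\na P_k\|_2\big).
\]
The integral over $\T^2$ is the same for both signs. It cancels when we subtract the two identities \eqref{green}, and \eqref{cancel} follows by duality.
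\end{proof}

\section{Div-curl system}

For $\theta$ of mean zero, let $\cL\theta$ be the harmonic gradient field on $S^\pm$ whose third component equals $\theta$ on $\{y_3=0\}$ and vanishes on the wall. By the regularity theory of the Neumann problem, $\cL$ maps $X^{\sigma-1/2}$ to $X^\sigma$ for $\sigma\ge1$, and it preserves $C^\alpha$ and $C^1_*$.

\begin{proposition}\label{prop:divcurl}
Let $Y,G\in H^1(S^\pm)$ and $\varpi=\curl Y$. Suppose that $\ba Y+G$ is divergence free, and that its third component equals $\theta$ on $\{y_3=0\}$ and vanishes on the wall. Then
\begin{equation}\label{dc1}
\|Y\|_{H^1}\le C(A,\|\na\ba\|_\infty)\big(\|\varpi\|_2+\|Y\|_2+\|\theta\|_{H^{1/2}}+\|G\|_{H^1}\big).
\end{equation}
If $G=0$ and $\|Y\|_{C^\alpha}\lesssim1$, then for admissible $\sigma$,
\begin{align}
\|Y\|_{X^\sigma}&\lesssim\|\varpi\|_{X^{\sigma-1}}+\|\theta\|_{X^{\sigma-1/2}}+\|\ba\|_{X^\sigma},\label{dc2}\\
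\|Y\|_{C^1_*}&\lesssim\|\varpi\|_\infty+\|\theta\|_{C^1_*}+\|\ba\|_{C^1_*}.\label{dc3}
\end{align}
\end{proposition}

\begin{proof}
Write $Y=Y^0+\na Q$, where $Y^0$ is divergence free and tangent to $\pa S^\pm$. Then $\|Y^0\|_2\le\|Y\|_2$, and Lemma \ref{lem:ell}(a) for the identity matrix gives $\|Y^0\|_{C^\alpha}\lesssim\|Y\|_{C^\alpha}$.

The field $\na Y^0_i-\be_i\times\varpi=\pa_iY^0$ is divergence free, and it is tangent to the boundary if $i=1,2$. Hence $Y^0_1,Y^0_2$ solve Neumann problems, and $Y^0_3$ solves a Dirichlet problem, with data $\be_i\times\varpi$ in divergence form. By \eqref{const},
\[
\|\na Y^0\|_2\lesssim\|\varpi\|_2,\qquad\|\na Y^0\|_{X^{\sigma-1}}\lesssim\|\varpi\|_{X^{\sigma-1}}.
\]
Reflect $Y^0_1,Y^0_2$ evenly and $Y^0_3$ oddly in $y_3$. The Biot--Savart law on a three-dimensional torus then gives $\|Y^0\|_{C^1_*}\lesssim\|\varpi\|_\infty+\|Y\|_2$.

The field $\ba Y+G-\cL\theta$ is divergence free and tangent to the boundary. So $Q$ solves \eqref{weak} with $\mathcal W=H^1(S^\pm)$ and data $\cL\theta-G-\ba Y^0$. Lemma \ref{lem:ell}(b) gives \eqref{dc1}. Under the further assumptions, these data are $\lesssim1$ in $C^\alpha$, and Lemma \ref{lem:ell}(c) and \eqref{prod} give \eqref{dc2} and \eqref{dc3}. Here the term $\|\ba\|\gtrsim1$ absorbs the constants.
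\end{proof}

\section{Reformulation of the problem}

In this section $U$ is a solution with admissible regularity $\sigma$ and $\cA(U(t))\le A$. We do not assume that it is stable. The equations read $\pa_tz+w\cdot\na z=-\rho^{-1}\na p$, that is,
\begin{equation}\label{flat}
\pa_tZ+V\cdot\na Z=-\rho^{-1}(\na\Phi)^{-T}\na P,\qquad V=J^{-1}(\mathbf w-\cE\theta\,\be_3).
\end{equation}
The field $V$ is a basic quantity, and $V_3=0$ on $\pa S^\pm$.

\subsection{The pressure}

We normalize $P$ to have mean zero.

\begin{lemma}\label{lem:P}
We have $\|P\|_{\cB}\lesssim B$ and $\|P\|_{X^\sigma}\lesssim N_\sigma$. For two solutions, $\|\ov P\|_{H^1}\le C_Md$.
\end{lemma}

\begin{proof}
Let $\varphi\in C^\infty(\ov\Omega)$ satisfy $\pa_3\varphi=0$ on the walls. At all times $\int_\Omega z\cdot\na\varphi=0$. Each phase is transported by the divergence-free field $w$, so differentiation in time gives
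\begin{equation}\label{pweak}
\int_\Omega\rho^{-1}\na p\cdot\na\varphi=\int_\Omega z_iw_j\pa_i\pa_j\varphi .
\end{equation}
Define $q_1,q_2\in H^1(\Omega)$ and $q_3\in H^1_0(\Omega)$ by requiring that $\int_\Omega(\na q_j-w_jz)\cdot\na\psi=0$ for all $\psi$ in the same space as $q_j$. Put $p_0=-\pa_jq_j$ and $P_0=p_0\circ\Phi$.

The function $Q_j=q_j\circ\Phi$ solves \eqref{weak} with the basic quantity $W_j\mathbf z$ as data. Lemmas \ref{lem:basic} and \ref{lem:ell} show that $\na Q_j$ obeys the first three bounds of Lemma \ref{lem:basic}. It obeys the fourth as well: $\ov Q_j$ solves \eqref{weak} with matrix $\ba_1$ and data $\ov{W_j\mathbf z}-\ov\ba\,(\na Q_j)_2$, and Lemma \ref{lem:ell}(b) applies. Consequently
\begin{equation}\label{P0}
\|P_0\|_{C^\alpha}\lesssim1,\qquad\|P_0\|_{\cB}\lesssim B,\qquad\|P_0\|_{X^\sigma}\lesssim N_\sigma,\qquad\|\ov P_0\|_{H^1}\le C_Md.
\end{equation}

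On the sheet, $[\na q_j]=[w_j](z\cdot n)n$, so $[p_0]=-([w]\cdot n)(z\cdot n)=0$. Thus $p_0\in H^1(\Omega)$. Taking $\psi=\pa_j\varphi$ and integrating by parts, we find
\[
\int_\Omega z_iw_j\pa_i\pa_j\varphi=\int_\Omega\na q_j\cdot\na\pa_j\varphi=-\int_\Omega p_0\Delta\varphi=\int_\Omega\na p_0\cdot\na\varphi .
\]
The functions $\varphi$ are dense in $H^1(\Omega)$, so \eqref{pweak} becomes
\begin{equation}\label{PP0}
\int_\Omega(\rho^{-1}\ba\na P-\ba\na P_0)\cdot\na\varphi\,dy=0\qquad\text{for all }\varphi\in H^1(\Omega).
\end{equation}
If the densities are equal, then $P-\rho P_0$ is constant and the lemma follows from \eqref{P0}. In general, the bounds in $\cB$ and $X^\sigma$ follow from \eqref{P0} and Lemma \ref{lem:dens}. The bound for $\ov P$ follows by testing the difference of the equations \eqref{PP0} with $\ov P$.
\end{proof}

By \eqref{flat} and Lemma \ref{lem:P},
\begin{equation}\label{dt}
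\|\pa_t(Z,W)\|_\infty\lesssim B,\qquad\|\pa_t(Z,W)\|_{X^{\sigma-1}}\le C(A,N_\sigma).
\end{equation}

\subsection{Evolution of the sheet}

We derive the wave equation of \cite{SWZ} in a general chart. Let $\Psi=\Theta^{-1}$ and $\mathcal F=\Psi_3-f(t,\Psi_1,\Psi_2)$, so that $\Gamma_t=\{\mathcal F=0\}$. For a vector field $v$ on one side of the sheet, let $\hat v=(v\cdot\na\Psi_1,v\cdot\na\Psi_2)|_{\Gamma_t}$, regarded as a function of $(t,y')$.

On the sheet, $(\pa_t+z\cdot\na)\mathcal F=0$ and $\na p\cdot\na\mathcal F=(\ba\na P)_3$. Applying the tangential operator $\pa_t+w\cdot\na$ to the first identity, we obtain on each side
\[
\pa_t^2f+(\hat z+\hat w)\cdot\na\pa_tf+\hat z_i\hat w_j\pa_i\pa_jf=-\rho^{-1}(\ba\na P)_3+\mathfrak r .
\]
Here $\mathfrak r=z_kw_l(\pa_k\pa_l\Psi_3-\pa_if\,\pa_k\pa_l\Psi_i)$ is the trace of a basic quantity. Multiply these two equations by $\kappa^\pm$ and add them. The result is
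\begin{equation}\label{wave}
Lf:=\pa_t^2f+2m\cdot\na\pa_tf+c_{ij}\pa_i\pa_jf=\fg,
\end{equation}
where
\begin{gather*}
m=\kappa^+\hat u^++\kappa^-\hat u^-,\qquad c=m\otimes m-g,\\
g[\xi]:=g_{ij}\xi_i\xi_j=\kappa^+(\hat h^+\cdot\xi)^2+\kappa^-(\hat h^-\cdot\xi)^2-\kappa^+\kappa^-([\hat u]\cdot\xi)^2,\\
\fg=-\frac{(\ba\na P)_3^++(\ba\na P)_3^-}{\rho^++\rho^-}+\kappa^+\mathfrak r^++\kappa^-\mathfrak r^- .
\end{gather*}
The vectors $h^\pm$ and $[u]$ are tangent to the sheet. Hence $g[\xi]$ is the quadratic form in \eqref{Lambda} evaluated at the tangential part of $\xi_i\na\Psi_i$, a vector of length comparable to $|\xi|$. In particular, $\min_{y',|\xi|=1}g[\xi]$ has the sign of $\Lambda$ and is comparable to it. By Lemma \ref{lem:basic} and \eqref{dt},
\begin{equation}\label{coef}
\|(m,g,c)\|_{\cB}+\|\pa_t(m,g,c)\|_\infty+\|\na_{t,y'}\na f\|_\infty\lesssim B,\qquad\|(m,g,c)\|_{X^{\sigma-1/2}}\lesssim N_\sigma .
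\end{equation}

\begin{lemma}\label{lem:g}
We have $\|\fg\|_{X^{\sigma-1/2}}\lesssim BN_\sigma$. For two solutions, $\|\ov\fg\|_{H^{1/2}}\le C_Md$.
\end{lemma}

\begin{proof}
The terms $\mathfrak r^\pm$ are covered by Lemma \ref{lem:basic}. In each strip,
\[
F:=\dv(\ba\na P)=-\rho J\,(\pa_iw_j\,\pa_jz_i)\circ\Phi .
\]
This is a sum of products $(\mathfrak q\,\pa Z)(\mathfrak q'\pa W)$ with basic quantities $\mathfrak q,\mathfrak q'$. By \eqref{prod}, each factor is $\lesssim N_\sigma$ in $X^{\sigma-1}$, and it is $\lesssim B$ in $L^\infty$. So $\|F\|_{X^{\sigma-1}}\lesssim BN_\sigma$. Apply \eqref{cancel} with $G=0$, multiply by $2^{k(\sigma-1)}$, and take the $\ell^r$ norm. By \eqref{com1} and Lemma \ref{lem:P}, the result is
\[
\lesssim\|F\|_{X^{\sigma-1}}+\|\ba\|_{W^{1,\infty}}\|\na P\|_{X^{\sigma-1}}+\|\na P\|_\infty\|\ba\|_{X^\sigma}\lesssim BN_\sigma .
\]

For the difference, apply \eqref{cancel} to $\ov{\ba\na P}=\ba_1\na\ov P+G$ with $G=\ov\ba\,\na P_2$. We have $\|\ov F\|_2\le C_Md$. Since $\na P_2\in L^\infty\cap W^{1,3}$ and $H^1\subset L^6$, we also have $\|G\|_{H^1}\le C_Md$. Take the $\ell^2$ norm, and use \eqref{com2} with $\beta=1$ and Lemma \ref{lem:P}.
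\end{proof}

\subsection{The equations for the vorticity and current}

From \eqref{flat} and $(\pa_t+V\cdot\na)\Phi=W$ we get
\[
\pa_tY+V\cdot\na Y+Y_k\na V_k=-\rho^{-1}\na P+Z_k\na W_k .
\]
Taking the curl gives, in $S^\pm$,
\begin{equation}\label{vort}
\pa_t\varpi+V\cdot\na\varpi=R:=\varpi\cdot\na V-\varpi\dv V+\na Z_k\times\na W_k .
\end{equation}
The term $R$ is a quadratic form in first derivatives of basic quantities. Hence
\begin{equation}\label{R}
\|R\|_{X^{\sigma-1}}\lesssim BN_\sigma,\qquad\|\ov R\|_2\le C_Md .
\end{equation}

\section{Uniform estimates}

\begin{proposition}\label{prop:energy}
Let $U$ be a solution on $[0,T]$ with admissible regularity $\sigma$, such that $\cA(U(t))\le A$ and $\Lambda(U(t))\ge A^{-1}$. Then
\[
N_\sigma(t)\le C\,N_\sigma(0)\exp\Big(C\int_0^tB(\tau)\,d\tau\Big),
\]
where $C$ depends only on $A$, $\sigma$, $\alpha$, $\Theta$ and $\rho^\pm$.
\end{proposition}

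\begin{proof}
{\bf Step 1.} The sheet. Put $D=\pa_t+m\cdot\na$. For a function $v(t,y')$, define
\[
e_k[v]^2=\int_{\T^2}|D\Delta_kv|^2+g[\na\Delta_kv]\,dy' .
\]
By stability, $e_k[v]$ is comparable to $\|\na_{t,y'}\Delta_kv\|_2$. We have
\[
L=D^2-\pa_i\,g_{ij}\pa_j+(\pa_ig_{ij}-Dm_j)\pa_j ,
\]
where the second term is in divergence form. Multiply $L\Delta_kv$ by $D\Delta_kv$, integrate by parts, and use \eqref{coef}. This gives
\begin{equation}\label{ek}
\frac d{dt}e_k[v]\lesssim Be_k[v]+\|\Delta_kLv\|_2+\|[\Delta_k,m]\cdot\na\pa_tv\|_2+\|[\Delta_k,c_{ij}]\pa_i\pa_jv\|_2 .
\end{equation}
Take $v=f$, integrate in time, and take the $\ell^r$ norm with weight $2^{k(\sigma-1/2)}$. By Lemma \ref{lem:g}, \eqref{coef} and \eqref{com1},
\begin{equation}\label{fest}
\|f(t)\|_{X^{\sigma+1/2}}+\|\theta(t)\|_{X^{\sigma-1/2}}\lesssim N_\sigma(0)+\int_0^tBN_\sigma\,d\tau .
\end{equation}

{\bf Step 2.} The vorticity and current. Write $\sigma-1=n+\beta$ with $n$ an integer and $0\le\beta<1$. For $|\nu|\le n$,
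\[
(\pa_t+V\cdot\na)\pa^\nu\varpi=\pa^\nu R-[\pa^\nu,V]\cdot\na\varpi .
\]
The commutator is a sum of products of derivatives of $\na V$ and of $\varpi$, of total order $|\nu|$. By \eqref{prod} and \eqref{R}, the right side is $\lesssim BN_\sigma$ in $X^\beta(S^\pm)$.

Put $I(t)=\int_0^tB$. The flow of $V$ preserves $S^\pm$. Between the times $\tau$ and $t$, it and its inverse have Lipschitz constant at most $e^{C(I(t)-I(\tau))}$. Composition with it satisfies a bound of the same form on $L^2$ and on $H^1$, and hence on $X^\beta$. Integration along the flow gives
\begin{equation}\label{west}
\|\varpi(t)\|_{X^{\sigma-1}}\lesssim e^{CI(t)}N_\sigma(0)+\int_0^te^{C(I(t)-I(\tau))}BN_\sigma\,d\tau .
\end{equation}

{\bf Step 3.} We have $\|\ba\|_{X^\sigma}\lesssim1+\|f\|_{X^{\sigma+1/2}}$. By \eqref{dc2} and \eqref{prod}, $N_\sigma$ is therefore $\lesssim1$ plus the left sides of \eqref{fest}, of \eqref{west}, and of its counterpart for $w$. Gronwall's inequality for $e^{-CI}N_\sigma$ completes the proof.
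\end{proof}

\section{Estimates for the difference of two solutions}

\begin{proposition}\label{prop:diff}
Let $U_1,U_2$ be solutions on $[0,T]$, $T\le1$, in the same chart. Suppose that both satisfy $\cA\le A$ and $N_s\le M$ for an admissible $s$, and that $\Lambda(U_1)\ge A^{-1}$. Then $d(t)\le C_Md(0)$.
\end{proposition}

\begin{proof}
By \eqref{wave},
\[
L_1\ov f=\ov\fg-2\ov m\cdot\na\theta_2-\ov c_{ij}\pa_i\pa_jf_2 .
\]
The functions $\ov m,\ov c$ are traces of functions whose $H^1$ norm is at most $C_Md$. The functions $\na\theta_2,\na^2f_2$ are traces of functions bounded in $L^\infty\cap W^{1,3}$. With Lemma \ref{lem:g}, this gives $\|L_1\ov f\|_{H^{1/2}}\le C_Md$. Use \eqref{ek} for $U_1$ and $v=\ov f$, with the weight $2^{k/2}$ in $\ell^2$, and bound the commutators by \eqref{com2} with $\beta=1/2$. Since also $\|\pa_t\ov f\|_2\le C_Md$, we obtain
\begin{equation}\label{d1}
\|\ov f(t)\|_{H^{3/2}}+\|\ov\theta(t)\|_{H^{1/2}}\le C_M\Big(d(0)+\int_0^td\,d\tau\Big).
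\end{equation}

By \eqref{vort},
\[
(\pa_t+V_1\cdot\na)\ov\varpi=\ov R-\ov V\cdot\na\varpi_2 .
\]
The right side has $L^2$ norm at most $C_Md$, by \eqref{R} and $\|\ov V\|_6\|\na\varpi_2\|_3\le C_Md$. By \eqref{flat} and Lemma \ref{lem:P}, also $\|\pa_t\ov Z\|_2\le C_Md$. So $\|\ov\varpi\|_2+\|\ov Z\|_2$ is bounded by the right side of \eqref{d1}.

Finally, $\ov{\mathbf z}=\ba_1\ov Y+\ov\ba\,Y_2$, and $\|\ov\ba\,Y_2\|_{H^1}\le C_M\|\ov f\|_{H^{3/2}}$. By \eqref{dc1}, the same bound holds for $\|\ov Y\|_{H^1}$, and hence for $\|\ov Z\|_{H^1}$. The field $\ov W$ is treated in the same way. Gronwall's inequality gives the claim.
\end{proof}

Two solutions with the same initial value lie in a common chart for a short time, since $f$ is continuous in time with values in $C^1$. So Proposition \ref{prop:diff} and a connectedness argument prove part 2 of Theorem \ref{thm:wp}.

\section{Existence, continuous dependence and continuation}

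We use the following existence theorem for smooth data. No lower bound on its time of existence is needed. For graphs and equal densities, the main theorem of \cite{SWZ} would serve equally well.

\begin{theorem}[{\cite[Theorem 2.2]{LX}}]\label{thm:LX}
Let $k\ge3$ be an integer, and let $U_0\in\cM^{3k/2}$ satisfy $\Lambda(U_0)>0$. Then \eqref{mhd} has a solution in $C([0,T];\cM^{3k/2})$ with these data, for some $T>0$.
\end{theorem}

Let $s$ be admissible. Fix a multiple $s_1$ of $3$ with $s_1\ge\max(6,s+1)$. At the levels $1$ and $s_1$ we use Sobolev norms. Choose $A$ so that $\cA(U_0)\le A/4$ and $\Lambda(U_0)\ge4/A$.

\subsection{Approximation of the data}

Let $\cY^\sigma$ be the linear space of triples $\bU=(f,\mathbf u,\mathbf h)$ with $f\in X^{\sigma+1/2}(\T^2)$ and $\mathbf u,\mathbf h\in X^\sigma(S)$ that satisfy \eqref{constraints}. The map $U\mapsto\bU$ is a homeomorphism from the states in our chart with $\cA<A$ onto an open subset of $\cY^s$. By \eqref{moser}, $N_{s_1}\lesssim1+\|\bU\|_{\cY^{s_1}}$. As in Lemma \ref{lem:basic}, $d\le C_M\|\ov\bU\|_{\cY^1}$.

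Let $\Pi$ act as the identity on $f$, as the Leray projection of $\Omega$ on $\mathbf u$, and as the Leray projections of $S^\pm$ on $\mathbf h$. It is a projection onto the constraints \eqref{constraints}. By \eqref{const}, it is bounded in the norms of all the spaces $\cY^\sigma$, and on $C^\alpha(S)$.

Extend the fields of $\bU_0$ from $S^\pm$ to $\T^2\times\R$, and decompose $\bU_0$ into Littlewood--Paley pieces in all variables. Let $b_i$ be $2^{is}$ times the $H^{1/2}\times L^2\times L^2$ norm of the $i$th piece. Define $\bU_0^j$ by summing the pieces with $i\le j$, restricting to $S^\pm$, and applying $\Pi$. Put
\[
c_j=2^{-j/2}+\sum_i2^{-|i-j|/2}b_i .
\]
The sequence $(c_j)$ belongs to $\ell^r$ and depends continuously on $\bU_0\in\cY^s$. We have $\bU_0^j\to\bU_0$ in $\cY^s$, and
\begin{equation}\label{env0}
\|\bU_0^j\|_{\cY^s}\lesssim\|\bU_0\|_{\cY^s},\quad1+\|\bU_0^j\|_{\cY^{s_1}}\lesssim2^{j(s_1-s)}c_j,\quad\|\bU_0^{j+1}-\bU_0^j\|_{\cY^1}\lesssim2^{-j(s-1)}c_j .
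\end{equation}
The convergence in $C^{1,\alpha}\times C^\alpha\times C^\alpha$ is uniform on bounded subsets of $\cY^s$. So there are $j_0$ and $M_0$, depending only on the bounds listed in Theorem \ref{thm:wp}, such that for $j\ge j_0$ the corresponding states satisfy
\[
\cA(U_0^j)\le A/2,\qquad\Lambda(U_0^j)\ge2/A,\qquad N_s(U_0^j)\le M_0 .
\]

\subsection{A common time of existence}

Let $U^j$ be the $\cM^{s_1}$ solution with data $U_0^j$. Put $M=2CM_0$, where $C$ is the constant of Proposition \ref{prop:energy} for $\sigma=s$. Consider the times up to which
\begin{equation}\label{boot}
\cA(U^j)\le A,\qquad\Lambda(U^j)\ge A^{-1},\qquad N_s(U^j)\le M .
\end{equation}
There $B\le C_M$, so Proposition \ref{prop:energy} gives $N_s\le CM_0e^{C_Mt}$. By \eqref{coef} and \eqref{dt}, the functions $Z,W,f,\na f$ are uniformly Lipschitz in time and space. Hence $\cA$ and $\Lambda$ change by at most $C_Mt^{1-\alpha}$. So there is $T\in(0,1]$, depending only on $A$ and $M_0$, such that the inequalities \eqref{boot} hold with a fixed margin for $t\le T$.

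Proposition \ref{prop:energy} with $\sigma=s_1$ also bounds $N_{s_1}(U^j)$. If $U^j$ existed only on $[0,t_1)$ with $t_1\le T$, then by \eqref{dt} it would have a limit in $H^{s_1-1}$ at $t_1$. This limit belongs to $\cM^{s_1}$, and Theorem \ref{thm:LX} would continue the solution. Thus every $U^j$ with $j\ge j_0$ exists on $[0,T]$ and satisfies \eqref{boot}. By \eqref{env0} and Propositions \ref{prop:energy} and \ref{prop:diff},
\begin{equation}\label{env}
N_{s_1}(U^j)\le C_M2^{j(s_1-s)}c_j,\qquad d(U^{j+1},U^j)\le C_M2^{-j(s-1)}c_j\qquad\text{on }[0,T].
\end{equation}

\subsection{Proof of Theorem \ref{thm:wp}}

We measure $U^j$ in the variables $(f,Z,W)$, with the norm of $X^{s+1/2}\times X^s\times X^s$. Extend $U^{j+1}-U^j$ from $S^\pm$ to $\T^2\times\R$. Since $s-1\ge1$ and $s_1-s\ge1$, \eqref{env} shows that its $i$th Littlewood--Paley piece has norm at most $C_M2^{-|i-j|}c_j$. By Young's inequality,
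\begin{equation}\label{tail}
\sup_{t\le T}\|U^{j'}-U^j\|\le C_M\|(c_i)_{i\ge j}\|_{\ell^r}\qquad(j'>j\ge j_0).
\end{equation}
Each $U^j$ is continuous in time in this norm. So $U^j$ converges in $C([0,T];\cM^s)$ to a limit $U$. By Lemma \ref{lem:P} the pressures converge too, and $U$ is a solution. This proves part 1.

Now let $U_0^n\to U_0$. For large $n$ the same $A,j_0,M_0,T$ can be used. The envelopes of $U_0^n$ converge in $\ell^r$, so the right side of \eqref{tail} tends to zero as $j\to\infty$, uniformly in $n$. For fixed $j$, Proposition \ref{prop:diff} gives $d(U^{n,j},U^j)\to0$ uniformly in time, while $N_{s_1}(U^{n,j})$ stays bounded. By interpolation, $U^{n,j}\to U^j$ in $C([0,T];\cM^s)$. This proves part 3.

If $U_0\in\cM^\sigma$, the $\cM^\sigma$ solution given by part 1 agrees with $U$ as long as it exists. Since $B$ is bounded on $[0,T]$, Proposition \ref{prop:energy} bounds its norm $N_\sigma$. Repeated use of part 1 extends it to $[0,T]$, which proves part 4. \qed

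\subsection{Proof of Theorem \ref{thm:bkm}}

Choose $A$ with $\cA\le A$ and $\Lambda\ge A^{-1}$ on $[0,T)$. Then
\[
\|(\na\phi,\ba)\|_{W^{1,\infty}}+\|\theta\|_{W^{1,\infty}}+\|\varpi\|_\infty\lesssim1+\mathfrak b .
\]
By \eqref{dc3} and \eqref{prod}, $\|(Z,W,\na\phi)\|_{C^1_*}\lesssim1+\mathfrak b$. So \eqref{log} gives $B\lesssim(1+\mathfrak b)\log(e+N_s)$. By Proposition \ref{prop:energy},
\[
\log(e+N_s(t))\lesssim\log(e+N_s(0))+\int_0^t(1+\mathfrak b)\log(e+N_s)\,d\tau .
\]
Gronwall's inequality shows that $N_s$ is bounded on $[0,T)$. Theorem \ref{thm:wp}, applied at a time close to $T$, continues the solution. \qed

\section{Nonexistence outside the stability region}

We prove Theorem \ref{thm:non}. By Section 8.1, $\cM^s$ is locally homeomorphic to the Hilbert space $\cY^s$, so it is a Baire space.

{\bf Step 1.} Reduction. Suppose that $\Lambda(U_0)=0$, so that $g[\xi]=0$ at some point $y_0'$ for some $\xi\ne0$. Adding the constant field $\eps(\xi,0)$ to $\mathbf u^+$ preserves \eqref{constraints} and changes $[\hat u]\cdot\xi$ by $\eps|\xi|^2/J$. For one sign of $\eps$ this makes $g[\xi]$ negative at $y_0'$. Thus $\{\Lambda=0\}$ is nowhere dense, and $\{\Lambda\le0\}$ is the closure of the open set $\{\Lambda<0\}$. It remains to show that each point of $\{\Lambda<0\}$ has a neighborhood in which the solvable data are meagre.

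Given such a point, choose a chart, $y_0'\in\T^2$, $\xi\in\Z^2\setminus\{0\}$, and a bounded open neighborhood $\mathcal O$ in $\cY^s$ on which
\[
\gamma:=\big(-g(y_0')[\xi]\big)^{1/2}\ge\gamma_0>0 .
\]
Let $\mathcal S_n$ be the set of data in $\mathcal O$ that have a solution on $[0,1/n]$ in this chart, with $\|U(t)\|_s\le n$ and $\|f(t)\|_\infty\le1-1/n$. Every solvable datum in $\mathcal O$ lies in some $\mathcal S_n$. We show that $\mathcal S_n$ is nowhere dense. The constants below may depend on $\mathcal O$, $\xi$ and $\gamma_0$.

{\bf Step 2.} A necessary condition for solvability. Take a datum in $\mathcal S_n$, and put $v=\langle\na\rangle^{s-1/2}f$. Section 5 did not use stability. So \eqref{wave}, \eqref{coef}, Lemma \ref{lem:g} and the Kato--Ponce commutator estimate give, for $t\le1/n$,
\begin{equation}\label{vb}
\|v\|_{H^1}+\|\pa_tv\|_2+\|Lv\|_2+\|(m,c)\|_{W^{1,\infty}_{t,y'}}\le C_n .
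\end{equation}
Let $\chi$ be a smooth real function with $\|\chi\|_2=1$, supported in $|y'-y_0'|<\varrho$. For a positive integer $\lambda$, put
\[
\langle a\rangle=\int_{\T^2}a\,\chi\,e^{-\mathrm i\lambda\xi\cdot y'}dy' .
\]
An integration by parts gives $\lambda|\langle v\rangle|\le C_{n,\chi}$, and the same holds with $\na\chi$ in place of $\chi$.

Let $m_0,c_0,\gamma$ be the values at $(0,y_0')$. In $\langle Lv\rangle$, move one spatial derivative off $v$ in each term containing one, and then replace $m,c$ by $m_0,c_0$. On the support of $\chi$, the coefficients change by at most $C_n(\varrho+t)$. Since $c_0[\xi]=(m_0\cdot\xi)^2+\gamma^2$, we obtain from \eqref{vb}
\[
\Big|\Big(\frac d{dt}+\mathrm i\lambda m_0\cdot\xi\Big)^2\langle v\rangle-\lambda^2\gamma^2\langle v\rangle\Big|\le C_n\lambda(\varrho+t)+C_{n,\chi}.
\]
Define
\[
\nu_\lambda(t)=\langle\pa_tv\rangle+\lambda(\mathrm im_0\cdot\xi+\gamma)\langle v\rangle .
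\]
Then $|\nu_\lambda|\le C_{n,\chi}$, and the left side of the last inequality is $|\nu_\lambda'+\lambda(\mathrm im_0\cdot\xi-\gamma)\nu_\lambda|$. Integrating over $[0,1/n]$ with the factor $e^{\lambda(\mathrm im_0\cdot\xi-\gamma)t}$ yields
\begin{equation}\label{nec}
|\nu_\lambda(0)|\le C_n\varrho+C_{n,\chi}\lambda^{-1}.
\end{equation}
The number $\nu_\lambda(0)$ is defined for every datum in $\mathcal O$, with $\pa_tv(0)=\langle\na\rangle^{s-1/2}\theta$, and it depends continuously on the datum. So \eqref{nec} holds on the closure of $\mathcal S_n$ in $\mathcal O$.

{\bf Step 3.} Violating the condition. Take any datum in $\mathcal O$ and any small $\eps>0$. Choose $\varrho$ with $C_n\varrho<\eps/4$, and fix $\chi$. Let $\vartheta_\lambda$ be the function $\langle\na\rangle^{1/2-s}(\chi\cos(\lambda\xi\cdot y'))$ minus its mean, and replace $\mathbf u$ by $\mathbf u+\eps\cL\vartheta_\lambda$ in both strips. This preserves \eqref{constraints} and moves the datum by at most $C\eps$ in $\cY^s$, with $C$ independent of $\chi$ and $\lambda$.

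For the original datum, the Riemann--Lebesgue lemma gives $\langle\pa_tv(0)\rangle\to0$ and $\lambda\langle v(0)\rangle\to0$ as $\lambda\to\infty$. The perturbation leaves $v(0)$ unchanged, keeps $m_0$ and $\gamma$ bounded, and adds $\eps/2+o(1)$ to $\langle\pa_tv(0)\rangle$. Hence the perturbed datum violates \eqref{nec} for large $\lambda$. So the closure of $\mathcal S_n$ has no interior point in $\mathcal O$. Baire's theorem, Step 1 and Theorem \ref{thm:wp} now give all the assertions of Theorem \ref{thm:non}. \qed

\section{Norm inflation for $s\le5/2$}

We prove Theorem \ref{thm:inf}, working in the identity chart. Let $\eta$ be smooth, with $\eta(x_3)=1$ for $x_3\le1/8$ and $\eta(x_3)=0$ for $x_3\ge1/4$. The steady solution $U_*$ is given by
\[
f=0,\qquad u=0,\qquad p=0,\qquad h^+=H^+:=\eta(x_3)\be_1,\qquad h^-=H^-:=\be_2 .
\]
It has $\Lambda(U_*)=\min(\kappa^+,\kappa^-)$. It suffices to prove the two bounds of the theorem up to constant factors independent of $\eps$.

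\subsection{The range $0<s\le3/2$}

Here the shear flows of DiPerna and Majda \cite{DM} suffice. For $a,b\in C_c^\infty((3/8,5/8))$, the field
\[
u^+=\Big(a(x_3),\ \eps n^{-s}b(x_3)\cos\big(n(x_1-ta(x_3))\big),\ 0\Big),
\]
with the other unknowns as in $U_*$, solves \eqref{mhd}. Since $H^{3/2}(\R)\not\subset W^{1,\infty}$, we can choose $a$ with $\|a\|_{H^{3/2}}\le\eps$ and with $|a'|$ as large as we like on some interval. Take $b$ supported in that interval, with $\|b\|_2=1$. For large $n$, the norm $\|u_2^+(t)\|_{H^s}^2$ is comparable to $\eps^2\int b^2(1+t^2a'^2)^s\,dx_3$. This proves the claim with $T=\eps$.

\subsection{A growing Euler flow}

\begin{lemma}\label{lem:euler}
Let $3/2<s\le5/2$ and $\eps>0$. There are $t_0\le\eps$ and a solution $v$ of the incompressible Euler equations, belonging to $C^1([0,t_0];H^k(\R^3))$ for all $k$, with $\|v(0)\|_{\dot H^s}\le\eps$ and $\|v(t_0)\|_{\dot H^s}\ge\eps^{-1}$.
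\end{lemma}

\begin{proof}
For $s<5/2$ this is \cite[Theorem 1.1]{Luo}. For $s=5/2$ we use the three-dimensional non-compact theorem of \cite{BL}. It gives a classical solution $v$ on an interval $[0,T_0]$, with $v(0)\in H^{5/2}$, $\|v(0)\|_{\dot H^{5/2}}\le\eps$ and $\curl v\in L^\infty_t(L^1\cap L^\infty)$, whose $\dot H^{5/2}$ norm is essentially unbounded on every interval $(0,t]$.

Suppose that the lemma fails for this $\eps$. Let $v_n$ be the smooth solutions whose data are mollifications of $v(0)$. They satisfy $\|v_n(t)\|_{\dot H^{5/2}}\le\eps^{-1}$ for $t\le\eps$, as long as they exist. Their vorticities are then bounded in $BMO$, so they exist on $[0,\eps]$ by \cite{KT}. By conservation of energy they are bounded in $H^{5/2}\subset L^\infty$. Since $\|\na v\|_q\le Cq$ for $q\ge2$,
\[
\frac d{dt}\|v_n-v\|_2^2\le Cq\,\|v_n-v\|_2^{2-2/q}.
\]
Yudovich's argument gives $v_n\to v$ in $L^2$ on a short time interval. There $v$ is bounded in $H^{5/2}$, which is a contradiction.
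\end{proof}

\subsection{The range $3/2<s\le5/2$}

Fix $v$ as in Lemma \ref{lem:euler}, with pressure $\pi\in C([0,t_0];H^1)$, and fix $0<\alpha<s-3/2$. Let $\lambda\to\infty$, and put $a=\lambda^{5/2-s}\ge1$. Constants may now depend on $v$, but not on $\lambda$.

{\bf Step 1.} The approximate solution. Let $\chi$ be a cutoff that equals $1$ near the origin and is supported in $|x|<1/8$. Put
\[
v_\lambda=\curl\big(\chi(x/\lambda)\psi\big),\qquad\psi=\curl(-\Delta)^{-1}v .
\]
We have $\psi\in C^1([0,t_0];L^6)$, and $\na(\chi(\cdot/\lambda))$ is bounded in $L^3$ and supported where $|x|\sim\lambda$. Hence $v_\lambda\to v$ in $C^1([0,t_0];H^k)$ for all $k$. With $x_*=(0,0,1/2)$, define
\[
u_\lambda=a\lambda^{-1}v_\lambda\big(at,\lambda(x-x_*)\big),\qquad p_\lambda=a^2\lambda^{-2}\chi(x-x_*)\,\pi\big(at,\lambda(x-x_*)\big)
\]
for $t\le T:=t_0/a$. These functions are supported in $|x-x_*|<1/8$, where $H^+=0$. The residual $\mathcal R=\pa_tu_\lambda+u_\lambda\cdot\na u_\lambda+\na p_\lambda$ satisfies
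\begin{equation}\label{res}
\int_0^T\|\mathcal R\|_2\,dt=o(a\lambda^{-5/2}).
\end{equation}
Moreover,
\[
\|u_\lambda\|_2\le Ca\lambda^{-5/2},\quad\|u_\lambda\|_{H^3}\le Ca\lambda^{1/2},\quad\|\na u_\lambda\|_\infty\le Ca,\quad\|u_\lambda\|_{C^\alpha}=o(1),
\]
and $\|u_\lambda(t)\|_{\dot H^s}=\|v_\lambda(at)\|_{\dot H^s}$.

Let $U$ be the smooth solution whose data are those of $U_*$, with $u^+=u_\lambda(0)$. Write $H$ for $H^\pm$ in $\Omega_t^\pm$, and put $e=(e_u,e_h)=(u-u_\lambda,h-H)$. Consider the maximal subinterval of $[0,T]$, starting at $0$, on which $U$ exists and
\begin{equation}\label{boot2}
\|f\|_{C^{1,\alpha}}+\|(u,h-H)\|_{C^\alpha}\le\eta_0,\qquad B\le Ka .
\end{equation}
Here $\eta_0\le1/8$ is a small constant, chosen so that the first bound implies $\Lambda\ge\Lambda(U_*)/2$. This fixes $A$. The constant $K$ is chosen below. By Proposition \ref{prop:energy}, on this interval
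\begin{equation}\label{N3}
N_3\le C_Ka\lambda^{1/2}.
\end{equation}

{\bf Step 2.} The error in $L^2$. In each phase,
\begin{align*}
(\pa_t+u\cdot\na)e_u-h\cdot\na e_h+\rho^{-1}\na(p-\rho^+p_\lambda)&=-e_u\cdot\na u_\lambda+e_h\cdot\na H-\mathcal R,\\
(\pa_t+u\cdot\na)e_h-h\cdot\na e_u&=-e_u\cdot\na H+e_h\cdot\na u_\lambda .
\end{align*}
Multiply by $\rho e_u$ and $\rho e_h$, integrate, and add the two phases. The terms with $h\cdot\na$ cancel because $h\cdot n=0$. The pressure term vanishes because $p-\rho^+p_\lambda$ and $e_u\cdot n$ are continuous across the sheet. Hence
\[
\frac d{dt}\|\sqrt\rho\,e\|_2\le Ca\|e\|_2+C\|\mathcal R\|_2 .
\]
Since $e(0)=0$ and $aT=t_0$, \eqref{res} gives $\|e\|_2=o(a\lambda^{-5/2})$.

{\bf Step 3.} Closing the bootstrap. We have $\|u_\lambda\|_\infty\le Ca/\lambda\to0$. So \eqref{comp3} and \eqref{N3} give, for $\lambda$ large depending on $K$,
\[
\|u_\lambda\circ\Phi\|_{H^3}\le Ca\lambda^{1/2},\qquad\|e\circ\Phi\|_{H^3}+\|e\|_{H^3}\le C_Ka\lambda^{1/2},
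\]
where $C$ does not depend on $K$. We interpolate with the $L^2$ bounds, using in particular $\|\cdot\|_{\cB}\lesssim\|\cdot\|_2^{1/6}\|\cdot\|_{H^3}^{5/6}$. For fixed $K$ this yields
\begin{equation}\label{small}
\|u_\lambda\circ\Phi\|_{\cB}\le Ca,\qquad\|e\circ\Phi\|_{\cB}=o(a),\qquad\|e\|_{C^\alpha}=o(1),\qquad\|e\|_{H^s}=o(1).
\end{equation}

On the sheet, $H^+=\be_1$ and $H^-=\be_2$. The two equations $h^\pm\cdot n=0$ therefore express $\na f$ as a smooth function of the traces of $e_h^\pm$ that vanishes at the origin. Also, $f$ has mean zero. So $\|f\|_{C^{1,\alpha}}=o(1)$ and $\|\na f\|_{\cB}=o(a)$. Finally, $\|H\circ\Phi\|_{\cB}\le C$ because $\phi$ is bounded in $C^{1,\alpha}$.

Thus $B\le C_1a+o(a)$ with $C_1$ independent of $K$, and the first quantity in \eqref{boot2} is $o(1)$. Take $K=2C_1$. For large $\lambda$, both bounds in \eqref{boot2} hold strictly. By \eqref{N3} and Theorem \ref{thm:wp}, $U$ exists and is smooth on all of $[0,T]$. By \eqref{small},
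\[
\|u^+(0)\|_{H^s}\le C_s\|v(0)\|_{\dot H^s}+o(1),\qquad\|u^+(T)\|_{H^s}\ge c_s\|v(t_0)\|_{\dot H^s}-o(1),
\]
with $C_s,c_s>0$ independent of $v$. Since $T\le t_0\le\eps$, Theorem \ref{thm:inf} is proved. \qed

\section{Appendix}

\subsection{Products and commutators}

Let $E^\beta$ denote $B^\beta_{q,r}$ with $\beta>0$, or $H^\beta$ with $\beta\ge0$, on $\T^2$ or on $S^\pm$. The following estimates are standard consequences of Bony's decomposition and, for $\beta=0$, of the Gagliardo--Nirenberg inequality; see \cite[Chapter 2]{BCD}. On a strip one first applies an extension operator. For $n=|\mu|+|\nu|$ and smooth $G$,
\begin{align}
\|\pa^\mu a\,\pa^\nu b\|_{E^\beta}&\le C\big(\|a\|_\infty\|b\|_{E^{\beta+n}}+\|b\|_\infty\|a\|_{E^{\beta+n}}\big),\label{prod}\\
\|G(y,a)\|_{E^\beta}&\le C(\|a\|_\infty)\,(1+\|a\|_{E^\beta}).\label{moser}
\end{align}
On $S^\pm$, for $s>5/2$,
\begin{equation}\label{log}
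\|a\|_{\cB}\le C(1+\|a\|_{C^1_*})\log(e+\|a\|_{H^s}).
\end{equation}
On a strip, the tangential norm $\|(2^{k\beta}\|\Delta_ka\|_q)_k\|_{\ell^r}$ is bounded by $C\|a\|_{E^\beta}$, by interpolation.

\begin{lemma}
On $\T^2$ or on $S^\pm$, for $\beta>1$,
\begin{equation}\label{com1}
\big\|\big(2^{k\beta}\|[\Delta_k,a]G\|_2\big)_k\big\|_{\ell^r}\le C\big(\|a\|_{W^{1,\infty}}\|G\|_{X^{\beta-1}}+\|G\|_\infty\|a\|_{X^\beta}\big).
\end{equation}
For $\beta=1$ on $S^\pm$, and for $\beta=1/2$ on $\T^2$,
\begin{equation}\label{com2}
\big\|\big(2^{k\beta}\|[\Delta_k,a]G\|_2\big)_k\big\|_{\ell^2}\le C\|a\|_{\cB}\|G\|_{H^{\beta-1}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $S_k=\sum_{j\le k}\Delta_j$ and $a_k=S_{k-3}a$. Then
\[
[\Delta_k,a]G=[\Delta_k,a_k]\sum_{|j-k|\le3}\Delta_jG-(a-a_k)\Delta_kG+\sum_{j>k-3}\Delta_k(\Delta_ja\,S_{j+6}G).
\]
The first two terms have $L^2$ norm at most $C2^{-k}\|a\|_{W^{1,\infty}}\sum_{|j-k|\le3}\|\Delta_jG\|_2$. Bound the $j$th summand of the last term by $C\|\Delta_ja\|_2\|G\|_\infty$ for \eqref{com1}, and by $C2^{j(1-\beta)}\|\Delta_ja\|_\infty\|G\|_{H^{\beta-1}}$ for \eqref{com2}. Young's inequality gives both estimates.
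\end{proof}

\subsection{Elliptic estimates in a strip}

Let $D$ be $S^+$, $S^-$ or $\Omega$, and let $\mathcal W$ be $H^1(D)$ or $H^1_0(D)$. Let $\ba$ be any symmetric matrix field with $\ba\gtrsim I$ and $\|\ba\|_{C^\alpha}\lesssim1$. When $D=\Omega$, H\"older, Besov and higher Sobolev norms are taken on $S$, so jumps across $\{y_3=0\}$ are allowed. We consider $Q\in\mathcal W$ such that
\begin{equation}\label{weak}
\int_D(\ba\na Q-G)\cdot\na\varphi=0\qquad\text{for all }\varphi\in\mathcal W .
\end{equation}
If $\mathcal W=H^1(D)$, we normalize $Q$ to have mean zero.

This is a Dirichlet, conormal or transmission problem with flat boundaries. Folding $S^-$ onto $S^+$ turns the last into an elliptic boundary problem for a system, so the classical $L^2$ and Schauder theories apply \cite{ADN}. If $\ba$ is constant on each strip, these theories and real interpolation give
\begin{equation}\label{const}
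\|\na Q\|_{E^\beta}\lesssim\|G\|_{E^\beta}\qquad\text{for }q\in\{2,\infty\}.
\end{equation}
For $\beta\ge1$, a term $\int_Dg\varphi$ on the right of \eqref{weak} adds at most $C\|g\|_{E^{\beta-1/2}}$ to this bound.

\begin{lemma}\label{lem:ell}
Solutions of \eqref{weak} satisfy the following estimates.
\begin{itemize}
\item[(a)] $\|\na Q\|_{C^\alpha}\lesssim\|G\|_{C^\alpha}$.
\item[(b)] $\|\na Q\|_{H^1}\le C(A,\|\na\ba\|_\infty)\|G\|_{H^1}$.
\item[(c)] $\|\na Q\|_{E^\beta}\lesssim\|G\|_{E^\beta}+\|G\|_{C^\alpha}\|\ba\|_{E^\beta}$ for $\beta\ge1$ and $q\in\{2,\infty\}$.
\item[(d)] $\|\na Q\|_{X^{\sigma-1}}\lesssim\|G\|_{X^{\sigma-1}}+\|Q\|_\infty\|\ba\|_{X^\sigma}$ for admissible $\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) are the classical Schauder and $H^2$ estimates. For (c) and (d) we may assume, by approximation, that $\ba$ and $G$ are smooth on each closed strip. Then so is $Q$.

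Take a partition of unity by functions $\chi$ supported in balls of radius $\varrho$. For each $\chi$, let $\tilde\chi$ be a cutoff on the doubled ball that equals $1$ on the support of $\chi$. Let $\ba_\chi$ be constant on each strip, and equal to a value of $\ba$ on the doubled ball in each strip that this ball meets. Then $\chi Q$ solves \eqref{weak} with the matrix $\ba_\chi$, with the data
\[
\chi G+Q\,\ba\na\chi-\tilde\chi(\ba-\ba_\chi)\na(\chi Q),
\]
and with the additional source $g=(G-\ba\na Q)\cdot\na\chi$. By \eqref{prod},
\begin{equation}\label{freeze}
\|\tilde\chi(\ba-\ba_\chi)\na(\chi Q)\|_{E^\beta}\le C\varrho^\alpha\|\na(\chi Q)\|_{E^\beta}+C_\varrho\|\na Q\|_\infty\|\ba\|_{E^\beta}.
\end{equation}
Fix $\varrho$, depending only on the implicit constants, so small that the first term is absorbed when we apply \eqref{const}. Estimating the other terms by \eqref{prod} and summing over $\chi$, we get
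\[
\|\na Q\|_{E^\beta}\lesssim\|G\|_{E^\beta}+\|\na Q\|_\infty\|\ba\|_{E^\beta}+\|\na Q\|_{E^{\beta-1/2}} .
\]
The last term is at most $\eps\|\na Q\|_{E^\beta}+C_\eps\|\na Q\|_\infty$. Together with (a), this proves (c).

For (d), take $E^\beta=X^{\sigma-1}$ and use \eqref{prod} with one derivative on $Q$. The last term of \eqref{freeze} becomes $C_\varrho\|Q\|_\infty\|\ba\|_{X^\sigma}$, and the other terms give
\[
\|\na Q\|_{X^{\sigma-1}}\lesssim\|G\|_{X^{\sigma-1}}+\|Q\|_\infty\|\ba\|_{X^\sigma}+\|Q\|_{X^{\sigma-1/2}} .
\]
We conclude by interpolating between $X^\sigma$ and $L^\infty$.
\end{proof}

The last lemma is needed only when $\rho^+\ne\rho^-$.

\begin{lemma}\label{lem:dens}
Let $\sigma$ be admissible, let $P_0\in H^1(\Omega)\cap X^\sigma(S)$, and let $P$ be the solution of \eqref{PP0} with mean zero. Then
\[
\|P\|_{\cB}\lesssim\|P_0\|_{\cB},\qquad\|P\|_{X^\sigma}\lesssim\|P_0\|_{X^\sigma}+\|P_0\|_{C^\alpha}\|\ba\|_{X^\sigma}.
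\]
\end{lemma}

\begin{proof}
Let $\psi$ be the trace of $P_0$ on $\{y_3=0\}$. The function $\rho(P_0-\cE\psi)$ belongs to $H^1(\Omega)$, since it vanishes on that plane. Hence, up to a constant,
\[
P=\rho(P_0-\cE\psi)+\mathcal T\psi,
\]
where $\mathcal T\psi$ solves \eqref{PP0} with $\cE\psi$ in place of $P_0$. By Lemma \ref{lem:ell}(a), $\mathcal T$ maps $C^{1,\alpha}(\T^2)$ to $C^{1,\alpha}(S)$.

The Neumann function $\mathcal G$ of $-\dv(\rho^{-1}\ba\na)$ satisfies $|\mathcal G(x,y)|\lesssim|x-y|^{-1}$; see \cite{KP}. The local Schauder estimate, applied on balls of radius comparable to $|x-y|$, gives
\[
|\na_y\mathcal G|\lesssim|x-y|^{-2},\qquad|\na_x\na_y\mathcal G|\lesssim|x-y|^{-3}.
\]
We also have $|\na\cE\psi|\lesssim|y_3|^{\alpha-1}\|\psi\|_{C^\alpha}$, and the integral of $|y_3|^{\alpha-1}$ over any ball of radius $R$ is $\lesssim R^{2+\alpha}$. Summing over dyadic shells in the formula
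\[
\mathcal T\psi(x)=\int_\Omega\na_y\mathcal G(x,y)\cdot\ba\na\cE\psi\,dy
\]
shows that $\mathcal T$ is bounded on $C^\alpha$. By real interpolation it is bounded on $\cB$, which proves the first estimate. We also get $\|P\|_\infty\lesssim\|P_0\|_{C^\alpha}$. The second estimate now follows from Lemma \ref{lem:ell}(d) with $G=\ba\na P_0$, and from \eqref{prod}.
\end{proof}

\end{document}
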